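\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.75cm]{geometry}

\def\pf{\noindent\emph{Proof: }}
\def\stop{\hfill$\Box$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\la}{\langle y\rangle}

\begin{document}

\title[The Supercritical Lin--Ni Conjecture]{The Lin--Ni Conjecture for Supercritical Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider positive solutions of $\Delta_g u-\lambda u+u^p=0$ on a compact manifold $(M^n,g)$, with the Neumann condition on the boundary. Lin and Ni conjectured that they are constant when $\lambda$ is small. We show: (i) For $p>5$ the conjecture holds on every $M$ and in every dimension $n\ge3$, with no assumption of symmetry, convexity or bounded energy; (ii) For $3\le d\le n-1$ and $p$ slightly less than $\frac{d+2}{d-2}$, the unit ball and the round sphere carry infinitely many solutions for every $\lambda>0$. Thus the conjecture holds for all supercritical exponents exactly when $n=3$, and in no higher dimension can the number $5$ be lowered.
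\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a smooth compact connected Riemannian manifold of dimension $n\ge3$, whose boundary may be empty. The main example is the closure of a smooth bounded domain in $\R^n$. For $\lambda>0$ and $p>1$ we consider classical solutions of
\begin{equation}\label{eq:main}
\Delta_g u-\lambda u+u^p=0,\quad u>0\quad\text{on } M,\qquad \partial_\nu u=0\quad\text{on }\partial M.
\end{equation}
The constant $\lambda^{\frac1{p-1}}$ is always a solution. C.-S. Lin and W.-M. Ni \cite{LN} conjectured, for domains in $\R^n$, that it is the only one when $\lambda$ is less than a positive number depending on $M$ and $p$.

For $p<\frac{n+2}{n-2}$ this was proved by Lin, Ni and Takagi \cite{LNT}. For $p=\frac{n+2}{n-2}$ the answer depends on the dimension and the geometry. It is positive on three dimensional convex domains by M. Zhu \cite{Z} and J. Wei and X. Xu \cite{WX}, and on closed three dimensional manifolds by H. Brezis and Y. Li \cite{BL}. O. Druet, F. Robert and J. Wei \cite{DRW} proved it for solutions of bounded energy on mean convex domains when $n=3$ or $n\ge7$. Counterexamples at the critical exponent were found in \cite{AY,BKP,RW,WWY1,WWY2}.

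For $p>\frac{n+2}{n-2}$ the Sobolev inequality no longer controls the equation, and solutions can concentrate on sets of positive dimension. To our knowledge the conjecture has been neither proved nor disproved for any supercritical exponent on any Euclidean domain, unless the solutions are assumed to be symmetric. This paper treats the supercritical case. It divides at $p=5$, whatever the dimension.

\subsection{Exponents Above Five}

The evidence for the conjecture in the supercritical case has been the following result.

\begin{thm}{\rm (Lin--Ni \cite{LN}).}
Let $M$ be a ball in $\R^n$ and $p>\frac{n+2}{n-2}$. If $\lambda$ is sufficiently small, then every radial solution of $(\ref{eq:main})$ is constant.
\end{thm}

Without symmetry, the available theory is the partial regularity of F. Pacard \cite{P} and the blow-up analysis of K. Wang and J. Wei \cite{WW}. Both start from a bound on the energy. Our first theorem supplies such a bound.

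\begin{thm}\label{thm:energy}
Let $p>5$ and $\Lambda>0$. There is $C=C(M,g,p,\Lambda)$ such that every solution of $(\ref{eq:main})$ with $\lambda\le\Lambda$ satisfies
$$\int_M|\nabla u|^2dv_g\le C\int_M u^p\,dv_g\le C\Vol(M)\,\lambda^{\frac p{p-1}}.$$
\end{thm}

From it we deduce the conjecture.

\begin{thm}\label{thm:const}
Let $p>5$. There is $\lambda_0=\lambda_0(M,g,p)>0$ such that for $0<\lambda<\lambda_0$ the only solution of $(\ref{eq:main})$ is $u\equiv\lambda^{\frac1{p-1}}$.
\end{thm}

\noindent
When $n=3$ this covers every supercritical exponent and every smooth bounded domain.

\subsection{Exponents Below Five}

At the critical exponent the following is known. In particular Theorem \ref{thm:const} is false for $n=3$ and $p=5$.

\begin{thm}{\rm (Wang--Wei--Yan \cite{WWY1,WWY2}).}
Let $p=\frac{n+2}{n-2}$. There are smooth bounded domains, nonconvex for $n\ge3$ and convex for $n\ge4$, on which $(\ref{eq:main})$ has infinitely many solutions for every $\lambda>0$.
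\end{thm}

Concentrating solutions with supercritical exponents were constructed for fixed $\lambda$ and $p\to\frac{n+2}{n-2}$ in \cite{DMPi}, and for large $\lambda$ and $p=p_d:=\frac{d+2}{d-2}$, $d<n$, in \cite{DMM}. A counterexample to the conjecture needs a fixed exponent and arbitrarily small $\lambda$. We obtain open intervals of such exponents.

\begin{thm}\label{thm:example}
For each $d\ge3$ there is $\varepsilon_d>0$ with the following property. Let $n\ge d+1$ and $p_d-\varepsilon_d<p<p_d$, and let $M$ be the closed unit ball of $\R^n$ or the round sphere $S^n$. Then for every $\lambda>0$ there is a sequence of solutions $u_N$ of $(\ref{eq:main})$ with
$$\max_M u_N\to\infty\qquad\text{and}\qquad\int_M|\nabla u_N|^2dv_g\to\infty.$$
\end{thm}

\noindent
For small $\varepsilon_d$ these exponents are supercritical. Since $p_3=5$, the number $5$ in Theorems \ref{thm:energy} and \ref{thm:const} is optimal in every dimension $n\ge4$, even on the ball and the sphere. We do not decide the remaining exponents in $\big(\frac{n+2}{n-2},5\big]$ when $n\ge4$.

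The method shares a tool with Y. Yan's compactness theorems \cite{Y} for the prescribed scalar curvature equation, which continue the work of R. Schoen and Y. Li. There the Pohozaev identity is applied both to dilations and to translations, and blow-up is excluded by playing the resulting estimates against each other. We use the same two families of vector fields. Since blow-up is not isolated in our problem, we apply them to the distribution of the energy as a whole. Dilations show that the energy is highly concentrated wherever $u$ is large. Translations, localized by the heat kernel, show that for $p>5$ it cannot be more concentrated than a measure of codimension two. The two estimates are incompatible when the energy is large. In Theorem \ref{thm:example} the Pohozaev identity determines on which side of $p_d$ the examples lie and, as in \cite{Y}, where they blow up.

\section{The Pohozaev Identity and Some Notations}\label{sec:notation}

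We write
$$\alpha=\frac2{p-1},\qquad a=2\alpha+2=\alpha(p+1).$$
Note that $a<3$ exactly when $p>5$, and $a=d$ exactly when $p=p_d$. In Sections \ref{sec:notation} to \ref{sec:const} we assume $p>5$ and $\lambda\le\Lambda$. The constants $c,C>0$ there depend only on $M,g,p,\Lambda$.

If $\partial M\neq\emptyset$ we replace $M$ by its double, using the distance to $\partial M$ as a coordinate, and extend $g$ and $u$ by reflection. The new metric is Lipschitz. By the Neumann condition the new function is $C^2$, and it solves the equation weakly and almost everywhere. So in these sections $M$ is closed and $g$ is Lipschitz.

Let
$$m=\int_Mu^p\,dv_g,\qquad E=\int_M|\nabla u|^2dv_g.$$
Integrating the equation gives $m=\lambda\int_M u$. By H\"older's inequality,
\begin{equation}\label{eq:mass}
m\le\Vol(M)\lambda^{\frac p{p-1}},\qquad \|\Delta_gu\|_{L^1}\le2m,
\end{equation}
and the mean value $\bar u$ is at most $\lambda^{\frac1{p-1}}$. We have $\lambda\int u^2=\lambda\int(u-\bar u)^2+\bar um$ and $\int u^{p+1}=E+\lambda\int u^2$. Hence the Poincar\'e inequality gives
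\begin{equation}\label{eq:lot}
\int_M\big(u^{p+1}+\lambda u^2\big)dv_g\le C(E+m).
\end{equation}

In local coordinates put $J=\sqrt{\det g}$, $G^{ij}=Jg^{ij}$ and $q=G^{ij}u_iu_j$, so that $q\,dx=|\nabla u|_g^2dv_g$. With the Euclidean divergence, the equation reads $\diver(G\nabla u)+J(u^p-\lambda u)=0$. Multiplication by $u$ gives
\begin{equation}\label{eq:Q}
\tfrac12\diver(G\nabla u^2)=q-J(u^{p+1}-\lambda u^2).
\end{equation}
Multiplication by $u_l$ gives the Pohozaev identity in differential form. With $F=\frac{u^{p+1}}{p+1}-\frac\lambda2u^2$, it is
\begin{equation}\label{eq:P}
\partial_l\big(\tfrac12q-JF\big)-\partial_j\big(G^{ij}u_iu_l\big)=\tfrac12(\partial_lG^{ij})u_iu_j-F\,\partial_lJ.
\end{equation}
We can use (\ref{eq:Q}) to eliminate $u^{p+1}$ from the left hand side. Since $\frac12-\frac1{p+1}=\frac1a$, the result is
\begin{equation}\label{eq:P2}
\partial_j\big(q\,\delta_l^j-a\,G^{ij}u_iu_l\big)=-\frac\alpha2\,\partial_l\diver(G\nabla u^2)+O\big(|\nabla u|^2+u^{p+1}+\lambda u^2\big).
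\end{equation}

\section{Initial Steps of the Proof of Theorem \ref{thm:energy}}

We begin with the dilations. The next proposition is a form of Pacard's $\varepsilon$-regularity theorem \cite{P}, and the proof uses his monotone quantity. We give the details because our coefficients are only Lipschitz.

\begin{prop}\label{prop:lower}
There are $r_0,c>0$ such that if $0<r\le r_0$ and $u(x)\ge r^{-\alpha}$, then
$$\int_{B_{5r}(x)}|\nabla u|^2dv_g\ge c\,r^{n-a}.$$
\end{prop}

\pf
We first select a point as in \cite{PQS}. Let $s(x)=u(x)^{-1/\alpha}$. If some $x'\in B_{s(x)}(x)$ has $s(x')<s(x)/2$, we move to $x'$ and repeat. As $u$ is bounded, we arrive at a point $z$ with $\dist(z,x)\le2r$ and $s(z)\le r$, such that $u\le2^\alpha u(z)$ on $B_{s(z)}(z)$.

Take a chart from a fixed finite atlas and change it affinely so that $z=0$ and $g_{ij}(0)=\delta_{ij}$. Replace $u$ by $r^\alpha u(ry)$, $|y|<2$, and rescale the equation accordingly. Then $G(0)=I$ and $J(0)=1$. The new $\lambda$ and the Lipschitz constants of $G$ and $J$ are at most $\kappa:=Cr_0$. With $\sigma=s(z)/r\le1$ we have $u(0)=\sigma^{-\alpha}$ and $u\le2^\alpha\sigma^{-\alpha}$ on $B_{\sigma/2}$. It suffices to prove $\int_{B_2}|\nabla u|^2\ge c$ when $\kappa$ is small.

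Let $\rho\le1$, and let $\zeta$ be a standard cut-off function for $B_\rho\subset B_{2\rho}$. Test the equation with $\zeta^{\alpha p}$ and integrate by parts twice. This gives $\int u^p\zeta^{\alpha p}\le C\rho^{-2}\int u\zeta^{\alpha}$. By H\"older's inequality,
\begin{equation}\label{eq:univ}
\int_{B_\rho}u^p\le C\rho^{n-\alpha p},\qquad\int_{B_\rho}u^2\le C\rho^{n-2\alpha}.
\end{equation}

\noindent\emph{Almost monotonicity.} Put $W_\rho=|\nabla u|^2+u^{p+1}+\rho^{-2}u^2$ and
$$\cE(\rho)=\rho^{a-n}\int_{B_\rho}W_\rho,\qquad
\Theta(\rho)=\rho^{a-n}\int_{B_\rho}\Big(\frac q2-\frac{Ju^{p+1}}{p+1}\Big)+\frac\alpha2\rho^{a-n-1}\int_{\partial B_\rho}u^2.$$
Let $\cE^*=\sup_{\rho\le1/2}\cE(\rho)$, which is finite because $u\in C^2$.

Integrate (\ref{eq:P}) against $y^l$ over $B_\rho$, and integrate (\ref{eq:Q}) over $B_\rho$. When $\kappa=0$, and $e=\frac12|\nabla u|^2-\frac{u^{p+1}}{p+1}$, the two identities are
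$$\int_{B_\rho}(ne-|\nabla u|^2)=\rho\int_{\partial B_\rho}(e-u_\rho^2),\qquad\int_{B_\rho}(|\nabla u|^2-u^{p+1})=\int_{\partial B_\rho}uu_\rho.$$
Because $ae-|\nabla u|^2=\alpha(|\nabla u|^2-u^{p+1})$, they give $\Theta'=\rho^{a-n-2}\int_{\partial B_\rho}(\rho u_\rho+\alpha u)^2$. In general $|G-I|+|J-1|\le C\kappa\rho$ on $B_\rho$, and the same computation gives
$$\Theta'(\rho)\ge-C\kappa\rho^{a-n}\Big(\int_{B_\rho}W_\rho+\rho\int_{\partial B_\rho}W_\rho\Big).$$
The integral of the right hand side over $[\rho/2,\rho]$ is at least $-C\kappa\rho\,\cE(\rho)$. Summing over dyadic intervals,
\begin{equation}\label{eq:mono}
\Theta(\rho_1)\le\Theta(\rho_2)+C\kappa\cE^*\qquad\text{for }0<\rho_1\le\rho_2\le\tfrac12.
\end{equation}

\noindent\emph{A bound for $\cE^*$.} Fix $0\le\beta\in C_c^\infty(1,2)$ with $\int\beta=1$. Let $\bar\Theta(\rho)=\int\beta(s)\Theta(s\rho)ds$ and $\phi(y)=\int_{|y|}^\infty\beta(s)s^{a-n}ds$. The function $\phi$ is smooth, supported in $B_2$, and equal to a positive constant on $B_1$. For $\rho\le\frac14$,
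$$\bar\Theta(\rho)\ge\rho^{a-n}\int\Big(\frac q2-\frac{Ju^{p+1}}{p+1}\Big)\phi\Big(\frac y\rho\Big),\qquad
\bigg|\rho^{a-n}\int(q-Ju^{p+1})\phi\Big(\frac y\rho\Big)\bigg|\le C.$$
The second inequality follows from (\ref{eq:Q}) and (\ref{eq:univ}). Hence $c\,\cE(\rho)\le\bar\Theta(\rho)+C$. By (\ref{eq:mono}),
$$\bar\Theta(\rho)\le\bar\Theta(\tfrac14)+C\kappa\cE^*\le C\cE(\tfrac12)+C\kappa\cE^*.$$
For $\frac14\le\rho\le\frac12$ we have $\cE(\rho)\le C\cE(\frac12)$. So $\cE^*\le C(1+\cE(\frac12))$ when $\kappa$ is small.

\smallskip
\noindent\emph{The lower bound.} The function $\sigma^\alpha u(\sigma y)$ equals $1$ at the origin and is bounded on $B_{1/2}$. By elliptic estimates its gradient is bounded on $B_{1/4}$. Thus for a fixed small $\theta\le\frac14$,
$$\Theta(\theta\sigma)\ge c\,\theta^{2\alpha}-C\theta^{2\alpha+2}\ge c_1>0.$$
By (\ref{eq:mono}), $c_1\le\bar\Theta(\frac14)+C\kappa\cE^*\le C\cE(\frac12)+C\kappa$. Therefore $\cE(\frac12)\ge c_2>0$ when $\kappa$ is small.

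Finally let $\delta=\int_{B_2}|\nabla u|^2$. Testing the equation with a cut-off function and using (\ref{eq:univ}), we get $\int_{B_{3/4}}u^p\le C(\delta^{1/2}+\kappa)$. By (\ref{eq:Q}), $\int_{B_{1/2}}u^{p+1}\le C\delta+C\int_{B_{3/4}}u^2$. So
$$c_2\le\cE(\tfrac12)\le C\delta+C(\delta^{1/2}+\kappa)^{2/p},$$
and $\delta\ge c$ when $\kappa$ is small.
\stop

\section{Ruling Out Large Energy}

We now use the translations. For a function or matrix field $f$ on the flat torus $T^n=\R^n/\mathbf Z^n$, we write $f_t=e^{t\Delta}f$ in this section.

\subsection{An Entropy Estimate}

It is known that the rank of a divergence free matrix valued measure bounds its dimension from below; see \cite{ADHR} and the references there. We need a quantitative statement of this kind that tolerates an error in the divergence.

\begin{lemma}\label{lemma:entropy}
Let $\cK$ be a compact convex set of symmetric $n\times n$ matrices, each having at least $n-2$ eigenvalues not less than $c_0>0$. Let $0<\eta<\frac12$. Suppose that $\mu\ge\eta$ is continuous on $T^n$ with $\int\mu=1$, and that $S$ is a continuous matrix field with $S/\mu\in\cK$. Put $H(t)=\int\mu_t\log\mu_t$. Then for $0<r\le\frac12$,
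$$(1-\eta)H(r^2)\le2\log\frac1r+C+C\Big(\log\frac1r\Big)^{\frac12}\int_r^1\|\diver S_{\rho^2}\|_{L^1}\,d\rho,$$
where $C$ depends only on $n,\cK,c_0,\eta$.
\end{lemma}

\pf
Let $f=\log\mu_t$ and $A=S_t/\mu_t$. By convexity $A\in\cK$. Define
$$\mathcal I(t)=\int\mu_t|\nabla f|^2=-\int\mu_t\Delta f=-H'(t),\qquad D(t)=\int\mu_t|\nabla A|^2.$$
Since $\partial_tA=\Delta A+2\nabla f\cdot\nabla A$, integration by parts gives $\frac d{dt}\int\mu_t|A|^2=-2D(t)$. As $A$ is bounded,
\begin{equation}\label{eq:D}
\int_0^1D(t)\,dt\le C.
\end{equation}

On $\R^n$ the function $e^{|x|^2/4t}\mu_t(x)$ is a positive superposition of exponentials of linear functions, so its logarithm is convex. This gives the flat case of Hamilton's inequality \cite{H},
\begin{equation}\label{eq:LYH}
-\Hess f\le\frac1{2t}I.
\end{equation}
It implies $f(x+2t\nabla f(x))\ge f(x)+t|\nabla f(x)|^2$. Since $\eta\le\mu_t\le Ct^{-n/2}$, we get
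\begin{equation}\label{eq:gradf}
|\nabla f|\le Ct^{-\frac12}\Big(\log\frac1r\Big)^{\frac12}\qquad\text{for }r^2\le t\le1.
\end{equation}

Choose a smooth $\varphi:\R\to[0,1]$ that vanishes on $(-\infty,c_0/2]$ and equals $1$ on $[c_0,\infty)$. Write $\varphi(s)=\psi(s)s$ with $\psi$ smooth, and let $\Pi=\varphi(A)$. Then $I-\Pi\ge0$ and $\tr(I-\Pi)\le2$. So by (\ref{eq:LYH}),
$$-\Delta f\le\frac1t-\Pi^{ij}f_{ij}.$$
Moreover $\mu_t\Pi=\psi(A)S_t$, and the matrix function $A\mapsto\psi(A)$ is Lipschitz on $\cK$. Hence
$$|\diver(\mu_t\Pi)|\le C|\diver S_t|+C\mu_t|\nabla A|.$$
Multiplying the previous inequality by $\mu_t$ and integrating by parts,
$$\mathcal I\le\frac1t+C(D\,\mathcal I)^{\frac12}+C\|\nabla f\|_{L^\infty}\|\diver S_t\|_{L^1}.$$
The middle term is at most $\eta\mathcal I+CD$. We integrate over $r^2\le t\le1$, and use (\ref{eq:D}), (\ref{eq:gradf}) and $H(1)\le C$.
\stop

\subsection{An Upper Bound for the Concentration}

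This is the step that requires $p>5$. As $a<3$, we can fix $\varepsilon>0$ with
$$c_0:=1-\varepsilon-\tfrac a3(1+\varepsilon)>0.$$
Let $\cK$ be the set of matrices $B-aP$, where $B$ and $P$ are symmetric, $\|B-I\|\le\varepsilon$, $P\ge0$ and $\tr P\le1+\varepsilon$. The third largest eigenvalue of such a $P$ is at most $\frac{1+\varepsilon}3$. So $\cK$ satisfies the hypothesis of Lemma \ref{lemma:entropy}. We also fix $\eta\in(0,\frac13)$ with
\begin{equation}\label{eq:eta}
(1-\eta)(1-3\eta)(2+\alpha)>2.
\end{equation}

Cover $M$ by $N_0$ small charts, regarded as subsets of $T^n$, in which $\|G-I\|\le\varepsilon$. Fix a smooth partition of unity subordinate to them. We may assume $E>0$. One member $\chi$ of the partition has $E_\chi:=\int\chi q\,dx\ge E/N_0$. Define $L$ and $r$ by
\begin{equation}\label{eq:L}
L=r^{-\alpha}=\frac{\eta E}{N_0m}.
\end{equation}
Theorem \ref{thm:energy} will follow from (\ref{eq:mass}) once we show $r\ge c$. So we may assume that $r$ is smaller than any given constant, and in particular that $m\le E$.

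On $T^n$ define
$$\mu=\frac{1-\eta}{E_\chi}\,\chi q+\eta,\qquad S=\frac{1-\eta}{E_\chi}\,\chi\big(qG-a\,G\nabla u\otimes G\nabla u\big)+\eta I.$$
Then $\int\mu=1$. Also $S/\mu\in\cK$, because $|G\nabla u|^2\le(1+\varepsilon)q$ and $I\in\cK$.

\begin{lemma}\label{lemma:div}
For $0<\rho\le1$ we have $\|\diver S_{\rho^2}\|_{L^1}\le C\big(1+\rho^{-1-\alpha}m/E\big)$.
\end{lemma}

\pf
Multiply (\ref{eq:P2}) by the Lipschitz function $\chi G^{kl}$, sum over $l$, and move this factor inside the outer derivatives. By (\ref{eq:Q}) and (\ref{eq:lot}),
$$\frac{E_\chi}{1-\eta}\,\partial_jS^{jk}=-\frac\alpha2\,\partial_l\big(\chi G^{kl}\diver(G\nabla u^2)\big)+R^k,\qquad\|R\|_{L^1}\le CE.$$
Recall that $\|\partial^jf_{\rho^2}\|_{L^1}\le C\rho^{-j}\|f\|_{L^1}$. Let $b$ denote any of the functions $\chi G^{kl}$. It is enough to show
\begin{equation}\label{eq:goal}
\big\|\partial\big(b\diver(G\nabla u^2)\big)_{\rho^2}\big\|_{L^1}\le C\big(\rho^{-1-\alpha}m+E\big).
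\end{equation}

Let $\ell=\rho^{-\alpha}$ and write $u^2=\Phi(u)+v$, where $v=(u-\ell)_+^2$. Then $\Phi\in C^{1,1}$, $0\le\Phi'\le2\ell$ and $\Phi''\ge0$. The function $\Delta_g\Phi(u)=\Phi'\Delta_gu+\Phi''|\nabla u|^2$ has integral zero on $M$. So by (\ref{eq:mass}),
$$\|\Delta_g\Phi(u)\|_{L^1}\le2\|\Phi'\Delta_gu\|_{L^1}\le8\ell m.$$
Thus $\Phi(u)$ contributes at most $C\rho^{-1}\ell m$ to (\ref{eq:goal}).

For $v$ we have
$$\|v\|_{L^1}\le\ell^{2-p}m=\rho^2\ell m,\qquad\|\nabla v\|_{L^1}\le2\|v\|_{L^1}^{1/2}E^{1/2}\le\ell m+\rho^2E,$$
and
$$b\diver(G\nabla v)=\partial_i\partial_j(bG^{ij}v)-\partial_i\big(v\,\partial_j(bG^{ij})\big)-G^{ij}\partial_ib\,\partial_jv.$$
So $v$ contributes at most $C\rho^{-3}\|v\|_{L^1}+C\rho^{-1}\|\nabla v\|_{L^1}\le C(\rho^{-1}\ell m+E)$.
\stop

By (\ref{eq:L}), $\int_r^1\|\diver S_{\rho^2}\|_{L^1}d\rho\le C(1+r^{-\alpha}m/E)\le C$. Lemma \ref{lemma:entropy} now gives
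\begin{equation}\label{eq:upper}
(1-\eta)H(r^2)\le2\log\frac1r+C\Big(\log\frac1r\Big)^{\frac12}+C.
\end{equation}

\subsection{Comparison with the Lower Bound}

Testing the equation with $\min(u,L)$ gives
$$\int_{\{u<L\}}|\nabla u|^2dv_g\le Lm=\frac{\eta E}{N_0}\le\eta E_\chi.$$
The integral of $\chi q$ over $\{\chi<\eta/N_0\}$ is also at most $\eta E_\chi$. Hence the set $\Sigma=\{u\ge L,\ \chi\ge\eta/N_0\}$ satisfies
$$\int_\Sigma\mu\ge(1-\eta)(1-2\eta)\ge1-3\eta.$$

Let $x\in\Sigma$. As $r$ is small, $\chi\ge\eta/(2N_0)$ on $B_{5r}(x)$. By Proposition \ref{prop:lower} this ball has $\mu$-measure at least $cr^{n-a}/E$. By (\ref{eq:L}) and (\ref{eq:mass}), $E\le Cr^{-\alpha}$. So the Gaussian lower bound for the heat kernel gives, for all $z\in\R^n$,
$$\mu_{r^2}(z)\ge c\,r^{\alpha-a}\exp\big(-C|z-x|^2/r^2\big).$$
Take the logarithm and average against the heat kernel centered at $x$. Since $a-\alpha=2+\alpha$,
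$$(\log\mu_{r^2})_{r^2}(x)\ge(2+\alpha)\log\frac1r-C\qquad\text{for }x\in\Sigma.$$
At every other point the left hand side is at least $\log\eta$. By the symmetry of the heat kernel,
$$H(r^2)=\int\mu\,(\log\mu_{r^2})_{r^2}\ge(1-3\eta)(2+\alpha)\log\frac1r-C.$$
In view of (\ref{eq:eta}), this and (\ref{eq:upper}) force $\log\frac1r\le C$. Theorem \ref{thm:energy} is proved.

\section{Ruling Out Nonconstant Solutions}\label{sec:const}

We prove Theorem \ref{thm:const}. Take $\Lambda=1$. By Theorem \ref{thm:energy}, $E<c\,r_0^{n-a}$ when $\lambda$ is small, where $c$ and $r_0$ come from Proposition \ref{prop:lower}. That proposition then gives $u<r_0^{-\alpha}$ on $M$. Thus $|\Delta_gu|\le Cu$, and the local maximum principle and (\ref{eq:mass}) give
$$\max_Mu\le C\|u\|_{L^p}\le C\lambda^{\frac1{p-1}}.$$
Let $\lambda_1>0$ be the first nonzero eigenvalue of $-\Delta_g$. Testing the equation with $u-\bar u$,
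$$\lambda_1\int_M(u-\bar u)^2\le\int_M(u^p-\bar u^p)(u-\bar u)\le p\,(\max_M u)^{p-1}\int_M(u-\bar u)^2\le C\lambda\int_M(u-\bar u)^2.$$
So $u\equiv\bar u$ when $\lambda$ is small, which proves the theorem.

\section{Proof of Theorem \ref{thm:example}}

The solutions will concentrate along a submanifold of codimension $d$ and oscillate rapidly along it. Their profile is a periodic solution that bifurcates from the standard bubble of $\R^d$. This kind of bifurcation was introduced by E.~N. Dancer \cite{D} for the equation $\Delta u-u+u^p=0$. The negative eigenvalue that produces it also causes the resonance in \cite{DMP,DMM}.

We will use one elementary estimate twice. Let $\varrho$ be the distance to a $k$-dimensional submanifold of a manifold of dimension $k+d$. Suppose that for all $\rho,s>0$, balls of radius $\rho$ have volume at most $C\rho^{k+d}$ and meet $\{\varrho\le s\}$ in volume at most $C\rho^ks^d$. Then for $\sigma>0$,
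\begin{equation}\label{eq:pot}
\int\dist(x,z)^{2-k-d}(1+\varrho(z))^{-d-\sigma}dz\le C(1+\varrho(x))^{2-d}.
\end{equation}
Indeed, the integral of $(1+\varrho)^{-d-\sigma}$ over $B_\rho(x)$ is always at most $C\rho^k$. It is at most $C\rho^{k+d}(1+\varrho(x))^{-d-\sigma}$ when $2\rho\le1+\varrho(x)$. Summing over dyadic $\rho$ gives (\ref{eq:pot}), because $d\ge3$.

\subsection{Periodic Solutions}

Let $\cC=\R^d\times(\R/2\pi\mathbf Z)$, with coordinates $(y,t)$, and let $\la=1+|y|$. We denote by $C_\tau$ the space of continuous functions on $\cC$ that are even in each of $t,y_2,\dots,y_d$ and have $\sup\la^\tau|v|<\infty$. The subspaces of functions that are even and odd in $y_1$ are $C_\tau^+$ and $C_\tau^-$.

Let $\cG f$ be the Newtonian potential in $\R^{d+1}$ of the periodic extension of $f$. By (\ref{eq:pot}), $\cG:C_{d+\sigma}\to C_{d-2}$ is bounded for $\sigma>0$. By the maximum principle, $\cG f$ is the only solution of $-\Delta v=f$ on $\cC$ that tends to $0$ as $|y|\to\infty$.

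\begin{prop}\label{prop:periodic}
If $\varepsilon_d$ is small and $p_d-\varepsilon_d<p<p_d$, there is a positive $U\in C_{d-2}^+$ with $U=\cG(U^p)$, such that the solutions $v\in C_{d-2}$ of $v=\cG(pU^{p-1}v)$ are exactly the multiples of $\partial_1U$. With $e=\frac12|\nabla U|^2-\frac{U^{p+1}}{p+1}$, it satisfies
\begin{equation}\label{eq:PU}
\int_\cC(\partial_iU)^2=\int_\cC e>0\quad(1\le i\le d),\qquad\int_\cC(\partial_tU)^2=(a-d)\int_\cC e.
\end{equation}
\end{prop}

\pf
We only consider $p$ with $(d-2)p>d+1$. Let $U\in C_{d-2}$ be a positive solution. Interior estimates on balls of radius $\la/2$ give $|\nabla U|\le C\la^{1-d}$. This justifies multiplying the equation by $y_i\,\partial_iU$, which gives the first identity in (\ref{eq:PU}). Multiplying by $U$ gives $\int|\nabla U|^2=a\int e$, and the second identity follows.

\smallskip
\noindent\emph{The linearization at the bubble.} Let $V(y)$ be a positive radial solution of $\Delta V+V^{p_d}=0$ on $\R^d$. Put $Q=p_dV^{p_d-1}$ and $Z=y\cdot\nabla V+\frac{d-2}2V$. We use the following known facts; see \cite{BE}. The operator $-\Delta-Q$ on $\R^d$ has exactly one negative eigenvalue. It is simple, and its eigenfunction $\varphi$ is positive, radial and exponentially decaying. The finite energy solutions of $\Delta v+Qv=0$ are spanned by $Z,\partial_1V,\dots,\partial_dV$.

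We dilate $V$ so that the negative eigenvalue is $-1$. For $V_\nu=e^{\frac{d-2}2\nu}V(e^\nu y)$ the eigenvalue is then $-e^{2\nu}$. Also $\int V_\nu^{p_d+1}$ is constant, and $\int V_\nu^{p_d+1}\log V_\nu$ has derivative $\frac{d-2}2\int V^{p_d+1}$. Differentiating these relations at $\nu=0$, we get
\begin{equation}\label{eq:trans}
p_d(p_d-1)\int_{\R^d}V^{p_d-2}Z\varphi^2=2\int_{\R^d}\varphi^2>0,\qquad\int_{\R^d}V^{p_d}Z\log V>0.
\end{equation}

The map $\cF(U,p)=U-\cG(U^p)$ is smooth near $(V,p_d)$ in $C_{d-2}^+\times\R$, since $\la^{d-2}U$ stays bounded above and below there. Its derivative in $U$ at $(V,p_d)$ is $v\mapsto v-\cG(Qv)$.

The operator $v\mapsto\cG(Qv)$ is compact on $C_{d-2}$. To see this, note that it is a norm limit of operators in which $Q$ has compact support. For those, $\cG(Qv)$ is harmonic outside a compact set, and comparison with $|y|^{2-d}$ bounds its norm by its supremum on a compact set. Compactness then follows from local elliptic estimates.

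Expanding in a Fourier series in $t$, we see that the kernel of $v\mapsto v-\cG(Qv)$ is spanned by $Z$ and $\varphi\cos t$ in $C^+_{d-2}$, and by $\partial_1V$ in $C^-_{d-2}$. As $\cG$ is symmetric, the range in $C^+_{d-2}$ is the orthogonal complement $\mathcal W$ of the kernel for the product $\int_\cC Qvw$.

\smallskip
\noindent\emph{The bifurcation.} Write $U=V+\nu Z+s\varphi\cos t+w$ with $w\in\mathcal W$. By the implicit function theorem, the $\mathcal W$-component of $\cF=0$ determines a smooth function $w(\nu,s,p)$. At $(0,0,p_d)$ we have $w=\partial_\nu w=\partial_sw=0$. It remains to solve
$$f_1:=\int_\cC QZ\,\cF=0,\qquad f_2:=\int_\cC Q\varphi\cos t\;\cF=0.$$
The symmetry $t\mapsto t+\pi$ shows that $f_2$ is odd in $s$. So $f_2=sh$ with $h$ smooth. At $(0,0,p_d)$ we have $f_1=h=\partial_\nu f_1=0$. Using $\cG(QZ)=Z$, $\cG(Q\varphi\cos t)=\varphi\cos t$ and (\ref{eq:trans}), we also find there
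$$\partial_pf_1=-\int_\cC V^{p_d}Z\log V\neq0,\qquad\partial_\nu h=-p_d(p_d-1)\int_\cC V^{p_d-2}Z\varphi^2\cos^2t\ne0.$$
Hence $f_1=h=0$ defines a smooth curve $(\nu(s),s,p(s))$, and we obtain positive solutions $U_s$ with $U_0=V$.

We have
$$s\int_\cC Q\varphi^2\cos^2t=\int_\cC Q\varphi\,U_s\cos t=-\int_\cC Q\varphi\,\partial_tU_s\sin t,$$
so $\int(\partial_tU_s)^2\ge cs^2$. By (\ref{eq:PU}), $a-d\ge cs^2$, and therefore $p_d-p(s)\ge cs^2$. It follows that $p'(0)=0$ and $p''(0)<0$. Thus $p'(s)<0$ for small $s>0$, and $p(s)$ fills an interval $(p_d-\varepsilon_d,p_d)$.

\smallskip
\noindent\emph{Nondegeneracy.} Let $s>0$ be small. The kernel of $D_U\cF(U_s,p(s))$ in $C^+_{d-2}$ is isomorphic to the kernel of the Jacobian of $(f_1,f_2)$ in the variables $(\nu,s)$. On the curve, $df_2=s\,dh$. So a vector $(\dot\nu,\dot s)$ in the latter kernel gives a vector $(\dot\nu,\dot s,0)$ tangent to the curve. It must vanish, because $p'(s)\ne0$.

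On $C^-_{d-2}$ the operators $v\mapsto v-\cG(pU_s^{p-1}v)$ are Fredholm and depend continuously on $s$. So the kernel has dimension at most one for small $s$. It contains $\partial_1U_s\neq0$.
\stop

We decrease $\varepsilon_d$ so that $a<d+1$. From now on $p$, $U$ and $\lambda$ are fixed, and constants may depend on them. We also fix $\tau$ with $d/p<\tau<d-2$. Then $\tau p>d$ and $2\tau+2>d$.

\subsection{Solutions up to a Multiplier}

Let $k=n-d\ge1$. We write points of the ambient Euclidean space as $x=(x',x'',x''')\in\mathbf C\times\R^k\times\R^l$, where $l=d-1$ for the sphere and $l=d-2$ for the ball. For a large integer $N$, call a function on $M$ \emph{symmetric} if it is invariant under
\begin{itemize}
\item the maps $x'\mapsto e^{2\pi i/N}x'$ and $x'\mapsto\overline{x'}$,
\item the group $O(k)$ acting on $x''$,
\item the reflection in each coordinate of $x'''$.
\end{itemize}

If $k=1$ we set $\theta=0$. If $k\ge2$, then $\theta$ is a parameter in an interval $[\theta_1,\theta_2]\subset(0,\frac\pi2)$, chosen so that
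\begin{equation}\label{eq:gamma}
\gamma(\theta):=(k-1)\cos^2\theta-(d+1-a)\sin^2\theta
\end{equation}
is positive at $\theta_1$ and negative at $\theta_2$. All estimates below are uniform in $\theta$. Let
$$\Gamma=\{|x'|=\cos\theta,\ |x''|=\sin\theta,\ x'''=0\},\qquad R=N/\cos\theta,\qquad M_N=(M,R^2g).$$
The submanifold $\Gamma$ has dimension $k$, and for the ball it lies in $\partial M$. Let $\varrho$ be the distance to $\Gamma$ in $M_N$, and put $\|v\|_\tau=\sup(1+\varrho)^\tau|v|$.

On the sphere we introduce coordinates near $\Gamma$ by
$$x=\Big(\xi\cos\big(\theta+\tfrac{y_1}R\big)e^{it/N},\ \xi\sin\big(\theta+\tfrac{y_1}R\big)\omega,\ \frac{\hat y}R\Big),\qquad\xi=\sqrt{1-|\hat y|^2/R^2}.$$
Here $\hat y=(y_2,\dots,y_d)$ and $\omega\in S^{k-1}$, with $\omega=1$ when $k=1$. On the ball we take $\hat y=(y_2,\dots,y_{d-1})$ and multiply the right hand side by $1-y_d/R$, where $y_d\ge0$. In that case we extend functions evenly in $y_d$.

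These coordinates are valid for $|y|<\delta R$, with $\delta>0$ fixed, and there $\varrho$ is comparable to $|y|$. A symmetric function becomes a function of $(y,t)\in\cC$ that is even in $t,y_2,\dots,y_d$. It is also even in $y_1$ when $k=1$. On such functions the coefficients of the Laplacian of $M_N$ converge to those of the Laplacian of $\cC$, smoothly for bounded $y$.

Let $\cG_N$ be the inverse of $-\Delta+\lambda R^{-2}$ on $M_N$, with the Neumann condition. The Green's function of $-\Delta_g+\lambda$ on $M$ is positive and at most $C\dist^{2-n}$, and this bound is invariant under rescaling. So by (\ref{eq:pot}),
\begin{equation}\label{eq:GN}
\|\cG_Nf\|_{d-2}\le C\|f\|_{\tau p},
\end{equation}
with $C$ independent of $N$.

Suppose that $f_N$ are symmetric and $\|f_N\|_{\tau p}\le C$. By elliptic estimates the functions $\cG_Nf_N$ are equicontinuous for bounded $y$. If moreover $f_N\to f$ locally uniformly on $\cC$, then
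\begin{equation}\label{eq:conv}
\cG_Nf_N\to\cG f\qquad\text{locally uniformly on }\cC.
\end{equation}
This is because every subsequential limit solves $-\Delta v=f$ and decays by (\ref{eq:GN}).

Let $\zeta\ge0$ be a smooth function that equals $1$ near $0$ and is supported in $[0,\delta)$. Put $U_N=\zeta(|y|/R)U$, regarded as a symmetric function on $M_N$. When $k\ge2$, fix $Y=\zeta_0(|y|)\partial_1U$, where $\zeta_0\geq0$ is a cut-off function such that $\int_\cC Y\partial_1U>0$. When $k=1$, the function $Y$, the number $c$ and the integral constraint below are to be omitted.

\begin{prop}\label{prop:reduce}
For large $N$ there are a symmetric function $u$ and a number $c=c_N(\theta)$, depending continuously on $\theta$, such that
\begin{equation}\label{eq:proj}
u=\cG_N(|u|^p+cY),\qquad\int_\cC Y(u-U_N)\,dy\,dt=0,
\end{equation}
and $\|u-U_N\|_\tau+|c|\to0$ as $N\to\infty$.
\end{prop}

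\pf
Both $U_N$ and $\cG_N(U_N^p)$ are bounded in the norm $\|\cdot\|_{d-2}$, and both converge locally uniformly to $U$. Since $\tau<d-2$, it follows that $\|U_N-\cG_N(U_N^p)\|_\tau\to0$.

The linearization of (\ref{eq:proj}) at $(U_N,0)$ is
$$\mathcal L_N(v,c)=\Big(v-\cG_N\big(pU_N^{p-1}v+cY\big),\ \int_\cC Yv\Big).$$
It is a compact perturbation of the identity on the space of pairs $(v,c)$ with $v$ continuous and symmetric. We claim that it has an inverse bounded independently of $N$, for the norm $\|v\|_\tau+|c|$.

If not, there are $(v_N,c_N)$ of norm one with $\mathcal L_N(v_N,c_N)\to0$. The functions $\cG_N(pU_N^{p-1}v_N+c_NY)$ are locally equicontinuous and bounded in $\|\cdot\|_{d-2}$. So a subsequence of $(v_N,c_N)$ converges locally uniformly to some $(v,c)$. The limit is nonzero, again because $\tau<d-2$. By (\ref{eq:conv}),
$$v=\cG(pU^{p-1}v+cY),\qquad v\in C_{d-2},\qquad\int_\cC Yv=0.$$
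If $k=1$, then $v$ is even in $y_1$, so $v=0$ by Proposition \ref{prop:periodic}. If $k\ge2$, we multiply by $pU^{p-1}\partial_1U$, integrate, and use $\cG(pU^{p-1}\partial_1U)=\partial_1U$. This gives $c\int Y\partial_1U=0$, so $c=0$. Then $v$ is a multiple of $\partial_1U$, and the constraint gives $v=0$. In both cases we have a contradiction, which proves the claim.

By (\ref{eq:GN}), the derivative of $u\mapsto\cG_N(|u|^p)$ is H\"older continuous with exponent $\min(1,p-1)$ on bounded sets for $\|\cdot\|_\tau$, uniformly in $N$. The contraction mapping theorem gives a solution of (\ref{eq:proj}) which tends to $(U_N,0)$ and is unique in a ball of fixed radius. For fixed $N$ the data depend continuously on $\theta$, and hence so does the solution.
\stop

\subsection{Location of the Blow-up}

When $k\ge2$ we still have to choose $\theta$ so that $c_N(\theta)=0$. We apply the Pohozaev identity to the vector field
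$$X=|x|^2(0,x'',0)-|x''|^2x,$$
which is tangent to the unit sphere. With $F=\frac{|u|^pu}{p+1}-\frac\lambda2R^{-2}u^2$, multiplying the equation by $X(u)$ gives
\begin{equation}\label{eq:PX}
\int_{M_N}\Big[\big(\tfrac12|\nabla u|^2-F\big)\diver X-\langle\nabla_{\nabla u}X,\nabla u\rangle\Big]=-c_N(\theta)\int_{M_N}Y\,X(u).
\end{equation}
There is no boundary term, because $\partial_\nu u=0$ and $X$ is tangent to $\partial M$. The endomorphism $\nabla X$ does not change when the metric is rescaled, so it is bounded independently of $N$.

We divide (\ref{eq:PX}) by $N(R\sin\theta)^{k-1}\Vol(S^{k-1})$, which is comparable to $R^k$, and let $N\to\infty$. Elliptic estimates show that $u\to U$ in $C^1$ for bounded $y$. On balls of radius comparable to $1+\varrho$ they also give $|\nabla u|\le C(1+\varrho)^{-\tau-1}$. Since $\varrho\le CR$, the integrand on the left is $O((1+\varrho)^{-2\tau-2})$. The set $\{\varrho\le s\}$ has volume at most $CR^ks^d$, and $2\tau+2>d$. So we may pass to the limit under the integral. The limit is
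\begin{equation}\label{eq:limit}
\int\big[e\diver X-\langle\nabla_{\nabla U}X,\nabla U\rangle\big]\,dy\,dt,
\end{equation}
where $\nabla X$ is frozen at a point of $\Gamma$. The integral is over $\cC$ for the sphere, and over $\cC\cap\{y_d>0\}$ for the ball.

At a point of $\Gamma$ the vectors $\partial_{y_i}$ and $\partial_t$ are orthonormal. Direct differentiation shows that $\nabla X$ has the eigenvalue $-\sin^2\theta$ in the direction of $t$, and $\cos^2\theta$ in the $k-1$ directions of $\omega$. The off-diagonal terms in (\ref{eq:limit}) vanish because $U$ is even in each variable. The diagonal terms in the directions $y_i$ vanish by the first identity in (\ref{eq:PU}). By the second identity, (\ref{eq:limit}) therefore equals
$$(k-1)\cos^2\theta\int e-\sin^2\theta\int\big(e-(\partial_tU)^2\big)=\gamma(\theta)\int e,$$
with $\gamma$ as in (\ref{eq:gamma}).

On the support of $Y$ we have $X=R\big(\sin\theta\cos\theta\,\partial_{y_1}+o(1)\big)$. Since $\int Y\partial_1U>0$, the integral on the right of (\ref{eq:PX}) is positive for large $N$. Hence $c_N(\theta_1)<0<c_N(\theta_2)$, and $c_N$ vanishes at some $\theta$ in between.

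For every $k\ge1$ we have now found a nonzero $u$ with $u=\cG_N(|u|^p)$. It is positive because the Green's function is positive, and it is smooth by elliptic regularity. The function $u_N=R^\alpha u$ solves (\ref{eq:main}) on $(M,g)$. Since $u$ converges to the nonconstant function $U$ near $\Gamma$, for some $c>0$ we have
$$\max_Mu_N\ge c\,R^\alpha,\qquad\int_M|\nabla u_N|^2dv_g=R^{a-n}\int_{M_N}|\nabla u|^2\ge c\,R^{a-n+k}=c\,R^{a-d}.$$
Both tend to infinity, because $p<p_d$ means $a>d$. Theorem \ref{thm:example} is proved.

\end{document}
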